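\documentclass[oneside,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{thmC}{Theorem~C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{outline}{Outline of the paper}
\newtheorem*{connot}{Conventions and Notation}

\newcommand{\Db}{\mathsf{D}^{\mathsf{b}}}
\newcommand{\Lt}{\otimes^{\mathbb{L}}}
\newcommand{\Tor}{\mathsf{Tor}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\curv}{\operatorname{\mathsf{curv}}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\nm}[1]{\lVert #1\rVert_t}

\begin{document}

\title{Cleft extensions and the entropies of endofunctors}
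\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Categorical entropy, Shifting numbers, Cleft extensions of rings, Smooth and proper dg categories, Growth of Betti numbers, Semicomputable numbers.}
\subjclass[2020]{18G80, 16E35, 16E05, 14F08, 03D78}

\begin{abstract}
We determine, over every field, the real numbers that occur as the categorical entropy of an endofunctor of a smooth and proper dg category. They are the non-negative upper semicomputable numbers, and all of them occur over finite dimensional algebras and on smooth projective varieties. In particular, the algebraicity question of Dimitrov, Haiden, Katzarkov and Kontsevich has a negative answer. We also determine the possible shifting numbers and, up to an elementary summand, the possible entropy functions. By means of cleft extensions, we then find all exponential growth rates of the minimal resolution of $\Lambda/\mathsf{rad}\,\Lambda$, for $\Lambda$ a finite dimensional algebra.
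\end{abstract}
\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

The entropy of an endofunctor $F$ of a triangulated category was defined by Dimitrov, Haiden, Katzarkov and Kontsevich \cite{DHKK} as a counterpart of topological entropy. It is a function of a real variable $t$. For a smooth and proper dg category with a generator $G$ it is given by
\begin{equation}\label{entropy}
h_t(F)=\lim_{n\to\infty}\frac1n\log\sum_{i\in\mathbb Z}\dim\mathsf{Hom}(G,F^nG[i])\,e^{-it},
\end{equation}
whatever the choice of $G$, see \cite[Theorem 2.6]{DHKK}. We call $h_0(F)$ the \emph{entropy} of $F$. The slope $\sigma(F)=\lim_{t\to+\infty}h_t(F)/t$ is the \emph{upper shifting number} of Fan and Filip \cite{FF}.

In the basic examples $e^{h_0(F)}$ is an algebraic number. This is so for the pullback along a surjective endomorphism of a smooth complex projective variety, by Kikuta and Takahashi \cite{KT}. It is asked in \cite[Section 4]{DHKK} whether algebraicity, of this number and of the curve $\{(e^t,e^{h_t(F)})\}$, is a general phenomenon for smooth and proper categories. Two analogous problems have been settled. Bell, Diller and Jonsson \cite{BDJ} found a rational map with transcendental dynamical degree. Hochman and Meyerovitch \cite{HM} showed that the entropies of $\mathbb Z^2$-shifts of finite type are the non-negative numbers $h$ that are \emph{upper semicomputable}, meaning that the set of rationals greater than $h$ is recursively enumerable.

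A related invariant of a finite dimensional algebra $\Lambda$ with radical $J$ is its \emph{curvature} (compare \cite{avramov})
\[
\curv\Lambda=\limsup_{n\to\infty}\beta_n^{1/n},\qquad \beta_n=\dim\Tor_n^\Lambda(\Lambda/J,\Lambda/J).
\]
It is algebraic when the series $\sum\beta_nz^n$ is rational, but Anick \cite{anick} showed that this series can be irrational.
\[
* \ \ * \ \ *
\]

We find all values of these three invariants. They are tied together by \emph{cleft extensions} \cite{beligiannis}. A trivial extension $\Lambda=\Delta\ltimes M$ gives functors
\begin{equation}\label{cleft}
\begin{tikzcd}
\mathsf{D}(\Delta) \arrow[rr, "\mathsf{i}"] & & \mathsf{D}(\Lambda) \arrow[rr, "\mathsf{e}"] \arrow[ll, "\mathsf{q}"', bend right] & & \mathsf{D}(\Delta) \arrow[ll, "\mathsf{l}"', bend right]
\end{tikzcd}
\end{equation}
where $\mathsf i$ and $\mathsf e$ are the restrictions, with left adjoints $\mathsf q$ and $\mathsf l$, and $\mathsf{ei}\simeq\mathsf{Id}\simeq\mathsf{ql}$. Kostas \cite{kostas} compares $\Lambda$ with $\Delta$ by resolving a module through the images under $\mathsf l$ of its iterates under $-\otimes_\Delta M$. This process terminates because $M$ is assumed perfect and nilpotent. We keep the process and drop both assumptions, so that the growth of the derived powers of $M$ becomes the growth of resolutions over $\Lambda$. To prescribe that growth we use retractions in a second way: we construct an algebra $\Gamma$ such that the identity functor of $\Gamma\times\Gamma$, doubled by a shift, factors through the derived category of $\Gamma$.
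\[
* \ \ * \ \ *
\]

Throughout, $k$ is an arbitrary field. Our first result is proved in Corollary \ref{numbers}.

\begin{thmA}
For a real number $h$, the following are equivalent:
\begin{itemize}
\item[(i)] $h$ is the entropy of a dg endofunctor of a smooth and proper dg category over $k$.
\item[(ii)] $h$ is the entropy of a bounded complex of finite dimensional bimodules over a directed $k$-algebra.
\item[(iii)] $h$ is the entropy of a Fourier--Mukai endofunctor of a smooth projective variety over $k$.
\item[(iv)] $h$ is non-negative and upper semicomputable.
\end{itemize}
In each of the settings \textnormal{(i)}, \textnormal{(ii)} and \textnormal{(iii)}, the upper shifting numbers are exactly the upper semicomputable real numbers.
\end{thmA}

So $e^{h_0(F)}$ can be $\pi$, or a number that no algorithm can approximate. The function $h_t(F)$ is also nearly unrestricted. Call $f\colon\mathbb R\to\mathbb R$ \emph{admissible} if it is convex, $f(t)-\max(\alpha t,\beta t)$ is bounded for some $\alpha\le\beta$, and the set $\{(t,q)\in\mathbb Q^2: f(t)<q\}$ is recursively enumerable. Part (i) below is Corollary \ref{necessary} and part (ii) is Corollary \ref{functions}.

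\begin{thmB}
The following hold:
\begin{itemize}
\item[(i)] If $F$ is a non-nilpotent dg endofunctor of a smooth and proper dg category, then $t\mapsto h_t(F)$ is admissible.
\item[(ii)] If $f$ is admissible, there are a complex of bimodules $F$ over a directed algebra and a Laurent polynomial $q$ with non-negative integer coefficients such that $h_t(F)=f(t)+\log q(e^t)$ for all $t$.
\end{itemize}
\end{thmB}

For instance, $h_t(F)$ can have a corner at every rational $t$, see Example \ref{corners}. Returning to \eqref{cleft}, we obtain in Corollary \ref{curvatures} the following.

\begin{thmC}
A real number $\kappa$ is the curvature of a finite dimensional $k$-algebra if and only if $\kappa=0$, or $\kappa\ge1$ and $\kappa$ is upper semicomputable.
\end{thmC}

We know of no earlier description of any of these sets. The closest earlier construction is OpenAI's algebra of infinite finitistic dimension \cite{openai}, and we borrow several steps from it. These are the three-vertex encoding of a finite presentation (going back to \cite{NRS}), the lifting of a doubled object from a Verdier quotient, and the replacement of a complex by a bimodule. In \cite{openai} a tensor functor is controlled on a family of test modules. Entropy is measured on a generator, so we need isomorphisms of bimodules, and these come from a self-referential choice of the presentation (Theorem \ref{selfsimilar}). That choice is in the spirit of the fixed-point tile sets of \cite{DRS}. Storing a real number as a frequency along an odometer, and checking it on ever larger scales, is an idea of \cite{HM}.

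\begin{outline}
Section 2 proves the restrictions on entropy. Section 3 expresses the curvature of a cleft extension through entropy. In Section 4 we construct the self-similar algebra. In Section 5 we use it to turn a machine with four stacks into a complex of bimodules, whose entropy function we compute exactly in Theorem \ref{realisation}. Theorems A, B and C are deduced in Section 6.
\end{outline}

\begin{connot}
Unadorned tensor products are over $k$, and paths are composed from left to right. A \emph{directed algebra} is the quotient of the path algebra of a finite acyclic quiver by an admissible ideal. Directed algebras are smooth and proper, and are closed under finite products and tensor products. A complex of bimodules $F$ is identified with the functor $-\Lt F$, and $F^n$ is its $n$-th derived tensor power. For a complex $X$ with finite dimensional total cohomology we write
\[
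\nm{X}=\sum_i\dim\mathsf H^i(X)\,e^{-it},\qquad\text{and we put}\qquad \lambda=e^t+1+e^{-t}.
\]
Thus $\nm{X[1]}=e^t\nm X$ and $\nm{X\otimes Y}=\nm X\nm Y$.
\end{connot}

\section{Entropy of endofunctors}

This section establishes the necessary conditions in Theorems A and B. A smooth and proper dg category is Morita equivalent to a smooth and proper dg algebra $A$, and its dg endofunctors are given by perfect $A$-bimodules, see \cite{toen}. We fix $A$ and a perfect bimodule $F$ with $F^n\neq0$ for all $n$. Formula \eqref{entropy} with $G=A$ reads $h_t(F)=\lim\frac1n\log\nm{F^n}$.

\subsection{Basic properties}

\begin{lem}\label{submult}
There is a Laurent polynomial $c$ with non-negative integer coefficients such that
\[
\nm{X\Lt_AY}\le c(e^t)\nm X\nm Y
\]
for all $t$ and all right and left dg modules $X$ and $Y$ with finite dimensional cohomology.
\end{lem}
\begin{proof}
The diagonal bimodule is a summand of a finite iterated extension of bimodules $(A\otimes A)[j]$. So $X\Lt_AY$ is a summand of an iterated extension of the complexes $(X\otimes Y)[j]$, for the same list of shifts.
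\end{proof}

\begin{lem}\label{basic}
Let $d_n$ be the degree of $\nm{F^n}$ as a Laurent polynomial in $e^t$. The following hold:
\begin{itemize}
\item[(i)] $h_t(F)=\inf_n\frac1n\log\bigl(c(e^t)\nm{F^n}\bigr)$. This is a convex function of $t$, and $h_0(F)\ge0$.
\item[(ii)] $\sigma(F)=\inf_n(d_n+\deg c)/n$.
\item[(iii)] There is $\alpha\le\sigma(F)$ with $0\le h_t(F)-\max(\alpha t,\sigma(F)t)\le h_0(F)$ for all $t$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma \ref{submult}, the sequences $\log(c(e^t)\nm{F^n})$ and $d_n+\deg c$ are subadditive, and the cohomology of $F^n$ lies in degrees $O(n)$. Fekete's lemma gives the formula in (i) and shows that $d_n/n$ converges to the infimum in (ii), which we call $\beta$. Each $\log\nm{F^n}$ is convex in $t$ and non-negative at $0$, so the same holds for $h_t(F)$.

For $t\ge0$ we have $e^{td_n}\le\nm{F^n}\le e^{td_n}\lVert F^n\rVert_0$. Hence $\beta t\le h_t(F)\le h_0(F)+\beta t$, and $\beta=\sigma(F)$. For $t\le0$ the same argument applies to the lowest exponents and gives $\alpha$.
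\end{proof}

\begin{lem}\label{operations}
Let $F$ be a complex of bimodules over a directed algebra $\Sigma$, let $N\ge1$, and let $V\neq0$ be a finite dimensional graded vector space. Each of the functions
\[
Nh_t(F),\qquad h_t(F)+\log\nm V,\qquad h_t(F)/N
\]
is the entropy function of a complex of bimodules over a directed algebra.
\end{lem}
\begin{proof}
For the first two take $F^N$ and $F\otimes V$. For the third, take the functor over $\Sigma^N=\Sigma\times\dots\times\Sigma$ that sends $(X_1,\dots,X_N)$ to $(X_N\Lt F,X_1,\dots,X_{N-1})$. Its $N$-th power is $F$ on each factor.
\end{proof}

\subsection{Semicomputability}
A finite list of matrices over $k$ is defined over a finitely generated subfield, in which arithmetic and equality are effective. So linear algebra with a fixed finite list of matrices is algorithmic, whatever the field $k$.

\begin{prop}\label{computable}
The function $(n,i)\mapsto\dim\mathsf H^i(F^n)$ is computable.
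\end{prop}
\begin{proof}
The bimodule $F$ is the image of a homotopy idempotent $\epsilon$ of a semi-free bimodule $P=\bigoplus_{a=0}^{\ell}A\otimes V_a\otimes A$. Here the $V_a$ are finite dimensional graded spaces and the differential maps $V_a$ into the summands of index greater than $a$. So $\dim\mathsf H^i(F^n)$ is the rank of $\epsilon^{\otimes n}$ on $\mathsf H^i(P^{\otimes_An})$.

Let $S\subseteq A$ be a finite dimensional graded subspace containing $1$, such that the differential of $P$ and $\epsilon$ map each $V_a$ into $\bigoplus_bS\otimes V_b\otimes S$. As a complex, $A$ is the sum of its cohomology and of two-dimensional contractible complexes. We can therefore choose finite dimensional subcomplexes $A_0\subseteq A_1\subseteq\cdots$ of $A$, with each inclusion into $A$ a quasi-isomorphism and with $SA_j+A_jS\subseteq A_{j+1}$. Put
\[
C_n(j)=\bigoplus_{a_1,\dots,a_n}A_{j+a_1}\otimes V_{a_1}\otimes A_{j+a_1+a_2}\otimes V_{a_2}\otimes\dots\otimes V_{a_n}\otimes A_{j+a_n}.
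\]
This is a subcomplex of $P^{\otimes_An}$. Filtering by $\sum a_i$ shows that the inclusion is a quasi-isomorphism. The map $\epsilon^{\otimes n}$ sends $C_n(0)$ into $C_n(2\ell+2)$. These two complexes and the map between them are built from a finite list of matrices independent of $n$, since only the $A_j$ with $j\le4\ell+2$ occur. So the rank can be computed.
\end{proof}

Lemma \ref{basic} and Proposition \ref{computable} give the following.

\begin{cor}\label{necessary}
The function $t\mapsto h_t(F)$ is admissible. The numbers $h_0(F)$ and $\sigma(F)$ are upper semicomputable, and $h_0(F)\ge0$.
\end{cor}

\section{Cleft extensions and curvature}

We now read off the growth of resolutions over a trivial extension from the entropy of its endofunctor. The \emph{Poincar\'e series} of $\Lambda$ is $\sum\beta_nz^n$. Its radius of convergence is $1/\curv\Lambda$.

\subsection{The Poincar\'e series of a cleft extension}
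The next proof is a derived form of the d\'evissage used throughout \cite{kostas}. The splitting it produces is known, see \cite{MY} and \cite{openai}.

\begin{prop}\label{series}
Let $\Delta$ be a directed algebra and $M$ a finite dimensional bimodule. The Poincar\'e series of $\Lambda=\Delta\ltimes M$ converges at $z=e^t$ if and only if $\sum_n\nm{M^n}e^{nt}$ converges.
\end{prop}
\begin{proof}
Let $X\in\Db(\Delta)$. The exact sequence $0\to M\to\Lambda\to\Delta\to0$ gives a triangle
\[
\mathsf i(X\Lt_\Delta M)\to\mathsf l(X)\to\mathsf i(X)\to\mathsf i(X\Lt_\Delta M)[1].
\]
Apply $\mathsf q$. If $X$ is a complex of projectives, the composite of $X=\mathsf{ql}(X)\to\mathsf{qi}(X)$ with the counit $\mathsf{qi}(X)\to X$ is the identity. So the resulting triangle splits:
\[
\mathsf{qi}(X)\cong X\oplus\mathsf{qi}(X\Lt_\Delta M)[1].
\]
Start with $X=\Delta$ and iterate. After $n$ steps the remainder $\mathsf{qi}(M^n)[n]$ lies in degrees at most $-n$. Therefore
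\[
\sum_j\dim\Tor_j^\Lambda(\Delta,\Delta)\,e^{jt}=\sum_n\nm{M^n}e^{nt}.
\]
In either argument of $\Tor^\Lambda$, the convergence of a series as on the left defines a thick subcategory of the bounded derived category. Since $\Delta$ has finite global dimension, $\Delta$ and $\Lambda/J=\Delta/\mathsf{rad}\,\Delta$ generate the same thick subcategory, on both sides. The claim follows.
\end{proof}

\begin{rem}
Suppose that $\Tor_i^\Delta(M,M^{\otimes j})=0$ for all $i,j\ge1$, which is condition (R) of \cite{kostas}. Then each $M^n$ is a module and $\dim M^n$ is determined by the action of $M$ on $K_0(\Delta)$. It satisfies a linear recurrence, so its growth rate is algebraic. The examples below depend on cancellation in $K_0$ between different cohomological degrees.
\end{rem}

\subsection{From complexes to bimodules}
The following construction is taken from \cite{openai}.

\begin{prop}\label{tobimodule}
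Let $F$ be a non-nilpotent bounded complex of finite dimensional bimodules over a directed algebra $\Sigma$, with cohomology in degrees at most $0$. There is a finite dimensional algebra $\Lambda=\Delta\ltimes M$ whose Poincar\'e series converges at $z=e^t$ if $h_t(F)+2t<0$ and diverges if $h_t(F)+2t>0$.
\end{prop}
\begin{proof}
After truncation, $F$ has terms $F_0,\dots,F_\ell$ placed in degrees $-\ell,\dots,0$. Let $C$ be the path algebra of $0\to1\to\dots\to\ell$ modulo the paths of length two. Then $N=\bigoplus F_i$ is a $\Sigma$-$(\Sigma\otimes C)$-bimodule, with $Ne_i=F_i$ and the arrows acting by the differential. The simple left $C$-module $S$ at the vertex $\ell$ has the projective resolution $Ce_0\to\dots\to Ce_\ell$. So the $(\Sigma\otimes C)$-$\Sigma$-bimodule $N'=\Sigma\otimes S$ satisfies $N\Lt_{\Sigma\otimes C}N'\cong F$.

Put $\Delta=\Sigma\times(\Sigma\otimes C)$ and $M=N\oplus N'$. For $n\ge1$,
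\[
M^{2n}\cong F^n\oplus(N'\Lt F^{n-1}\Lt N),\qquad M^{2n+1}\cong(F^n\Lt N)\oplus(N'\Lt F^n).
\]
By Lemma \ref{submult}, the series $\sum\nm{M^n}e^{nt}$ converges exactly when $\sum\nm{F^n}e^{2nt}$ does. Now apply Proposition \ref{series} and the root test.
\end{proof}

\section{Self-similar algebras}

In this section we construct a directed algebra whose derived category can store a word of any length. We first attach an algebra with three vertices to a presentation. We then find a presentation so economical that several copies of this algebra are a retract of the algebra presented.

\subsection{Presentations}
A finite presentation of a $k$-algebra is \emph{plain} if each relation equates two sums of words in the generators. Its \emph{length} is the number of generators plus the total number of letters and summands in the relations. It is \emph{elementary} if each relation has one of the forms
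\[
xy=z,\qquad x+y=z,\qquad x=1,
\]
for generators $x,y,z$. A plain presentation of length $n$ can be turned into an elementary one with $O(n)$ generators. Indeed, add generators for $1$ and for $0$ (the latter with the relation $x+x=x$), and one for each multiplication and addition that is performed.

\begin{defn}
Let $\mathcal P$ be an elementary presentation. The algebra $\Gamma(\mathcal P)$ has vertices $0,1,2$. It has arrows $s$ and $x$ from $0$ to $1$, and arrows $s'$ and $x'$ from $1$ to $2$, where $x$ runs through the generators. Its relations are $sx'=xs'$ for all $x$, together with
\[
xy'=zs',\qquad xs'+ys'=zs',\qquad xs'=ss'
\]
for the relations $xy=z$, $x+y=z$ and $x=1$ of $\mathcal P$, respectively.
\end{defn}

If $\mathcal P$ has $n$ generators, then it has $O(n^3)$ relations. So, for a fixed finite set $\Omega$, the product $\Gamma(\mathcal P)^\Omega$ has a plain presentation of length $O(n^3)$.

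\begin{lem}\label{compression}
For each $m\ge1$ there is an algebra $R_m$, with a plain presentation of length $O(m^2)$, that has the following property. If $B$ has an elementary presentation with at most $2^m$ generators, then the matrix algebra $\mathsf M_N(B)$ with $N=2^{6m}$ is a direct factor of $R_m$.
\end{lem}
\begin{proof}
Let $E=\mathsf M_2(k)^{\otimes m}$, with diagonal matrix units $p_a$ for $a\in I=\{0,1\}^m$. The algebra $H=E^{\otimes6}\cong\mathsf M_N(k)$ has a plain presentation of length $O(m^2)$ on the matrix units of its $6m$ factors $\mathsf M_2(k)$. Adjoin as generators the flips $\sum_{i,j}e_{ij}\otimes e_{ji}$ of all pairs of these factors. The length remains $O(m^2)$. Any permutation of the six copies of $E$ is now conjugation by a word of length $O(m)$ in the flips, whose inverse is the reversed word.

Adjoin generators $X,C_1,C_2,C_3$. Let $X'$ and $X''$ be the conjugates of $X$ under the exchange of the first copy of $E$ with the second and with the third. Let $C_j'$ be the conjugate of $C_j$ under the exchange of the first three copies with the last three. Define $R_m$ by the following further relations, of total length $O(m)$:
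\begin{itemize}
\item[(a)] $X$ commutes with the diagonal units of the factors $\mathsf M_2(k)$ in the first copy of $E$, and with all matrix units of the factors in the other five copies.
\item[(b)] Each $C_j$ commutes with the diagonal units of the factors in the first three copies, and with all matrix units of the factors in the last three.
\item[(c)] $C_j^2=C_j$, and $C_j'$ commutes with $X$, $C_1$, $C_2$ and $C_3$.
\item[(d)] $C_1XX'=C_1X''$, \ $C_2X+C_2X'=C_2X''$ \ and \ $C_3X=C_3$.
\end{itemize}

As $H$ is a full matrix algebra, $R_m=H\otimes Z$, where $Z$ is generated by the matrix entries of $X,C_1,C_2,C_3$ subject to the entries of these relations. Relations (a) and (b) say that
\[
X=\sum_{a}p_a\otimes1^{\otimes5}\otimes x_a,\qquad C_j=\sum_{a,b,c}p_a\otimes p_b\otimes p_c\otimes1^{\otimes3}\otimes\gamma^j_{abc}
\]
with $x_a,\gamma^j_{abc}\in Z$. Relations (c) say that the $\gamma^j_{abc}$ are central idempotents. Relations (d) say that, for all $a,b,c\in I$,
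\[
\gamma^1_{abc}(x_ax_b-x_c)=0,\qquad\gamma^2_{abc}(x_a+x_b-x_c)=0,\qquad\gamma^3_{abc}(x_a-1)=0.
\]
So $Z$ is a product, indexed by the assignments of values $0$ and $1$ to the $\gamma^j_{abc}$. Each factor is generated by the $x_a$ subject to the selected elementary relations, and every elementary presentation on $2^m$ generators occurs. A presentation with fewer generators can be padded with generators equal to $1$.
\end{proof}

\subsection{Lifting a retraction}
We write $W=k\oplus k[1]$.

\begin{prop}\label{lifting}
Let $\mathcal P$ be an elementary presentation of an algebra $R$, and put $\Gamma=\Gamma(\mathcal P)$. Let $B$ be a directed algebra whose quiver has no path of length three. Assume that $\mathsf M_N(B)$ is a direct factor of $R$ for some $N\geq 1$. Then there are a finite dimensional $B$-$\Gamma$-bimodule $U$ and a bounded complex $D$ of finite dimensional $\Gamma$-$B$-bimodules such that
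\[
U\Lt_\Gamma D\cong B\otimes W
\]
in the derived category of $B$-bimodules.
\end{prop}
\begin{proof}
The rows of length $N$ over $B$ form a $B$-$R$-bimodule $Y$. Let $\psi\colon B\to R$ be the non-unital embedding onto the top left corner of $\mathsf M_N(B)$. Then $Y\psi(1)=B$ as a $B$-bimodule. Let $U$ have a copy of $Y$ at each vertex, with $s,s'$ acting as the identity and $x,x'$ acting as $x\in R$.

Let $\mathcal K$ be the homotopy category of bounded complexes of finitely generated projective $\Gamma$-$B$-bimodules, and let $\Phi=U\otimes_\Gamma-\colon\mathcal K\to\Db(B^{\mathsf e})$. Let $\mathcal T$ be the idempotent completion of $\mathcal K/\mathsf{Ker}\,\Phi$. By \cite[Theorem 1.5]{BS}, the category $\mathcal T$ is triangulated and $\Phi$ extends to a triangle functor on $\mathcal T$, because $\Db(B^{\mathsf e})$ is idempotent complete.

\emph{Step 1: the projective $B$-bimodules lift to $\mathcal T$.} Put $G_i=\Gamma e_i\otimes B$, so that $\Phi(G_i)=Y\otimes B$. Right multiplication by an arrow $a\colon i\to i+1$ is a map $\rho_a\colon G_i\to G_{i+1}$. The functor $\Phi$ sends $\rho_s$ and $\rho_{s'}$ to identities, so both are invertible in $\mathcal T$. Put $\xi_x=\rho_s^{-1}\rho_x\in\End_{\mathcal T}(G_0)$. The relation $sy'=ys'$ gives $\rho_{y'}=\rho_{s'}\rho_y\rho_s^{-1}$. The three other types of relations of $\Gamma$ then give
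\[
\xi_y\xi_x=\xi_z,\qquad\xi_x+\xi_y=\xi_z,\qquad\xi_x=1.
\]
So $x\mapsto\xi_x$ defines a homomorphism $R^{\op}\to\End_{\mathcal T}(G_0)$. Its image commutes with the left multiplications of $B$ on the second factor of $G_0$. The functor $\Phi$ sends $r\in R$ to right multiplication by $r$ on $Y$.

Let $G$ be the summand of $G_0$ cut out by $\psi(1)$. Restricting along $\psi$ gives a unital homomorphism $B^{\op}\otimes B\to\End_{\mathcal T}(G)$. We have $\Phi(G)=B\otimes B$, and $\Phi$ carries this homomorphism to the standard isomorphism $B^{\op}\otimes B\cong\End_{B^{\mathsf e}}(B\otimes B)$. Since $\mathcal T$ is idempotent complete, we obtain an additive functor $\Theta$ from the finitely generated projective $B$-bimodules to $\mathcal T$ such that $\Phi\Theta$ is isomorphic to the inclusion.

\emph{Step 2: the diagonal lifts to $\mathcal T$.} As there are no paths of length three, the reduced bar resolution of $B$ over its vertex idempotents has the form
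\[
0\to P_2\xrightarrow{d_2}P_1\xrightarrow{d_1}P_0\to B\to0.
\]
Let $C$ be the cone of $\Theta(d_2)$. Since $\Theta(d_1)\Theta(d_2)=0$, the map $\Theta(d_1)$ factors through some $g\colon C\to\Theta(P_0)$. Let $Z$ be the cone of $g$. Now $\Phi(C)\cong\mathsf{coker}\,d_2$, and $\Phi(g)$ is a map of bimodules whose composite with $P_1\to\mathsf{coker}\,d_2$ is $d_1$. So $\Phi(g)$ is injective with cokernel $B$, and $\Phi(Z)\cong B$.

\emph{Step 3: doubling.} The object $Z$ is the image of an idempotent $\epsilon$ on an object of $\mathcal K/\mathsf{Ker}\,\Phi$. The cone of $1-\epsilon$ lies in this quotient, so it is represented by some $D\in\mathcal K$. In $\mathcal T$ it is isomorphic to $Z\oplus Z[1]$. Hence $\Phi(D)\cong B\oplus B[1]$.
\end{proof}

\begin{thm}\label{selfsimilar}
For every finite non-empty set $\Omega$ there are a directed algebra $\Gamma$ and bounded complexes $U_a$, $D_a$ of finite dimensional $\Gamma$-bimodules, for $a\in\Omega$, such that in $\Db(\Gamma^{\mathsf e})$
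\[
U_a\Lt_\Gamma D_b\cong\begin{cases}\Gamma\otimes W&\text{if }a=b,\\0&\text{if }a\ne b.\end{cases}
\]
\end{thm}
\begin{proof}
The algebra $R_m$ has an elementary presentation $\mathcal P_m$ with $O(m^2)$ generators. Put $\Gamma=\Gamma(\mathcal P_m)$ and $B=\Gamma^\Omega$. Then $B$ has an elementary presentation with $O(m^6)$ generators, and for large $m$ this number is at most $2^m$. By Lemma \ref{compression}, a matrix algebra over $B$ is then a direct factor of $R_m$. Apply Proposition \ref{lifting}, and decompose $U=\bigoplus U_a$ and $D=\bigoplus D_b$ along the factors of $B$.
\end{proof}

\section{Stack machines and bimodules}

Theorem \ref{selfsimilar} allows us to read $U_a$ as ``push $a$'' and $D_a$ as ``pop $a$''. We use it to attach a complex of bimodules to a machine. Entropy counts runs from all configurations, including meaningless ones, so we weight the machine in such a way that the intended runs dominate.

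Let $\mathbb D=\{0,1\}^2$ be the set of \emph{digits}. Fix once and for all the alphabet
\[
\Omega=\{\#\}\ \sqcup\ \bigl(\{0,1\}\times\mathbb D\bigr)\ \sqcup\ \bigl(\mathbb D\times\{0,1,\text{blank}\}\bigr),
\]
and fix $\Gamma$, $U_a$ and $D_a$ as in Theorem \ref{selfsimilar}.

\subsection{The bimodule of a machine}

\begin{defn}
A \emph{machine} consists of a finite set $Q$ of states and a set of \emph{rules}
\[
\rho\colon(q;a_1,\dots,a_4)\mapsto(q';w_1,\dots,w_4),
\]
with at most one rule for each left-hand side. Here $q,q'\in Q$, $a_j\in\Omega$, and each $w_j$ is a word over $\Omega$ of length at most two. Each rule carries a non-zero finite dimensional graded vector space $V_\rho$, its \emph{weight}.
\end{defn}

A \emph{configuration} is a state together with four infinite words, the \emph{stacks}, whose first letters are the top symbols. The rule $\rho$ applies in state $q$ if the top symbols are $a_1,\dots,a_4$. It removes them, puts $w_j$ on stack $j$, and passes to $q'$. A \emph{run} is a finite sequence of rules that can be applied in turn to some configuration. Its weight $V_\gamma$ is the tensor product of the weights of its rules.

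For a run $\gamma$, let $u_j$ be the prefix of the initial stack $j$ consisting of the letters that get removed at some point, and let $u_j'$ be the word left in its place. The \emph{excess} of $\gamma$ is
\[
s(\gamma)=\sum_{j=1}^4\bigl(|u_j|+|u_j'|\bigr).
\]
It is at most $12$ for a single rule. It is subadditive under concatenation: the removed word of a concatenation is that of the first run followed by a suffix of that of the second, and symmetrically for the word left behind.

For words $u=a_1\cdots a_i$ and $u'=b_1\cdots b_j$, put
\[
[u|u']=D_{a_1}\Lt\cdots\Lt D_{a_i}\Lt U_{b_j}\Lt\cdots\Lt U_{b_1}.
\]
Let $\Sigma$ be the product of copies of $\Gamma^{\otimes4}$ indexed by $Q$. The \emph{complex of the machine} is the complex of $\Sigma$-bimodules
\[
F=\bigoplus_\rho\ [a_1|w_1]\otimes[a_2|w_2]\otimes[a_3|w_3]\otimes[a_4|w_4]\otimes V_\rho.
\]
On the summand of $\rho$, the algebra $\Sigma$ acts through the factor $q$ on the left and through the factor $q'$ on the right.

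\begin{prop}\label{estimate}
There is an integer $r\geq 1$, independent of the machine, such that for all $n\ge1$ and all $t$
\[
\max_\gamma\nm{V_\gamma}\lambda^{-r(s(\gamma)+1)}\ \le\ \frac{\nm{F^n}}{(1+e^t)^{4n}}\ \le\ (12n+1)\,|Q|\,\max_\gamma\nm{V_\gamma}\lambda^{r(s(\gamma)+1)},
\]
where $\gamma$ ranges over the runs of length $n$.
\end{prop}
\begin{proof}
If $u'$ is empty, then $[u|u']\Lt[a|w]=[ua|w]$. If $u'=bu''$, then by Theorem \ref{selfsimilar} this product is $[u|wu'']\otimes W$ when $a=b$, and is zero otherwise. These formulas are the operations of a stack. By induction and the K\"unneth formula, a sequence of $n$ rules contributes zero to $F^n$ unless it is a run, and
\begin{equation}\label{power}
F^n\cong\bigoplus_\gamma V_\gamma\otimes\bigotimes_{j=1}^4\Bigl([u_j|u_j']\otimes W^{\otimes(n-|u_j|)}\Bigr).
\end{equation}

Every Laurent polynomial in $e^t$ with non-negative integer coefficients is bounded by a power of $\lambda$. So Lemma \ref{submult} gives an integer $r_0$ such that
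\[
\nm{[u|u']}\le\lambda^{r_0(|u|+|u'|+1)}\qquad\text{for all }u,\ u'\text{ and }t.
\]
Letting $t\to\pm\infty$, we see that the cohomology of $[u|u']$ lies in degrees of absolute value at most $r_0(|u|+|u'|+1)$. Moreover $[u|u']\ne0$, because
\[
[\emptyset|u]\Lt[u|u']\Lt[u'|\emptyset]\cong\Gamma\otimes W^{\otimes(|u|+|u'|)}.
\]
Hence $\nm{[u|u']}\ge\lambda^{-r_0(|u|+|u'|+1)}$. Also $\nm W=1+e^t$ lies between $1$ and $\lambda$. So the norm of the summand of $\gamma$ in \eqref{power} differs from $\nm{V_\gamma}(1+e^t)^{4n}$ by a factor between $\lambda^{-r_1(s(\gamma)+1)}$ and $\lambda^{r_1(s(\gamma)+1)}$, where $r_1=4r_0+1$. This gives the lower bound.

A run of length $n$ is determined by its initial state and the words $u_1,\dots,u_4$. So at most $|Q|(|\Omega|+1)^{4s}$ of them have excess $s$, and $0\le s\le12n$. Since $\lambda\ge3$, the upper bound holds with $r=r_1+4|\Omega|$.
\end{proof}

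\subsection{The machine of a closed set}
A subset $K\subseteq[0,1]^2$ is \emph{effectively closed} if it is the complement in $[0,1]^2$ of the union of a recursively enumerable family of open rational rectangles. For a non-empty compact $K$ we put
\[
f_K(t)=\max_{(x,y)\in K}\,(xt+y\log2).
\]
Fix a non-empty effectively closed $K$. A sequence $\xi=((x_m,y_m))_{m\ge1}$ of digits has the \emph{value} $v(\xi)=(\sum x_m2^{-m},\sum y_m2^{-m})$.

Choose a Turing machine, the \emph{verifier}, with the following behaviour. It has a one-way infinite tape with a read-only track holding $\xi$, and a work track over $\{0,1,\text{blank}\}$ that is initially blank. It starts on the first square, and halts if and only if $v(\xi)\notin K$. Such a machine exists: it searches for a prefix of $\xi$ whose closed dyadic square lies in one of the rectangles. Let $K_m$ be the set of values of the sequences on which the verifier performs at least $m$ steps. These are decreasing compact sets with intersection $K$, so
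\begin{equation}\label{limit}
f_{K_m}(t)\searrow f_K(t)\qquad\text{for every }t.
\end{equation}

We call a symbol in $\{0,1\}\times\mathbb D$ a \emph{cell}; it consists of a \emph{bit} and a digit. The state of our machine records a phase, a stored digit and a state of the verifier. Its rules are the following. A stack that is not mentioned is left unchanged, and where no instruction applies there is no rule.

\begin{itemize}
\item[(1)] Move the top cell of stack $2$ to stack $1$ and flip its bit. If the bit was $1$, stay in phase (1). If it was $0$, store the digit of this cell and pass to phase (2).
\item[(2)] If the top of stack $1$ is a cell, move it to stack $2$ and put its digit, with a blank work symbol, on stack $3$. If the top is $\#$, reset the verifier to its initial state and pass to phase (3).
\item[(3)] Move the top cell of stack $2$ to stack $1$ and perform one step of the verifier. Its scanned square is the top of stack $3$, the squares to the right lie beneath it, and the squares to the left lie on stack $4$, where $\#$ marks the left end. If the moved cell has bit $1$, pass to phase (4). There is no rule if the verifier has halted.
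\item[(4)] If the top of stack $1$ is a cell, move it to stack $2$ and delete the top symbol of each of the stacks $3$ and $4$, unless that symbol is $\#$. If the stacks $1$, $3$ and $4$ all show $\#$, pass to phase (1). A rule of this last kind is called a \emph{tick}.
\end{itemize}

Put $b=120r+1$. A tick with stored digit $(x,y)$ has weight
\[
(k[1]\oplus k\oplus k[-1])^{\otimes b}\otimes k^{2^y}[x],
\]
whose norm is $\lambda^b\exp(xt+y\log2)$. All other rules have weight $k$.

A \emph{cycle} is a run that starts in phase (1) with $\#$ on top of the stacks $1$, $3$ and $4$, and ends with its first tick. The steps after any tick, up to and including the next one, form a cycle. At the start of a cycle, number the symbols of stack $2$ from the top by $1,2,\dots$. The \emph{height} of the cycle is the position $m$ of the first cell with bit $0$.

In a cycle of height $m$, phase (1) adds $1$ to the binary number formed by the bits and stores the $m$-th digit. Phase (2) copies the first $m$ digits to stack $3$, with the first one on top. Phase (3) performs $m$ steps of the verifier, which read only these $m$ squares. Phase (4) erases them. The phases take $m$, $m+1$, $m$ and $m+1$ steps, so the cycle has length $4m+2$. It does not change the digits on stack $2$.

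\begin{lem}\label{cycles}
Let $\gamma$ consist of $N\ge1$ consecutive cycles, of greatest height $H$. Let $\xi$ be any sequence that begins with the digits of the first $H$ cells, and let $(x,y)=v(\xi)$. The following hold:
\begin{itemize}
\item[(i)] $\gamma$ has length $10N+4H+O(\log^22N)$ and excess at most $2H+8$.
\item[(ii)] $\log\nm{V_\gamma}=N(b\log\lambda+xt+y\log2)+O(\log2N)$.
\item[(iii)] If $N\ge2^m$, then $(x,y)\in K_m$.
\end{itemize}
The implied constants depend only on $t$.
\end{lem}
\begin{proof}
Let $c$ be the number formed by the initial bits of the first $H$ cells. The $i$-th cycle has height $m$ exactly when $c+i\equiv2^{m-1}\pmod{2^m}$. So the number $N_m$ of cycles of height $m$ satisfies $|N_m-N2^{-m}|<1$. Put $\mu=\lceil\log_2N\rceil$. A cycle has height greater than $\mu$ exactly when $2^\mu$ divides $c+i$, and this happens at most once.

(i) We have $\sum_{m\ge1}m2^{-m}=2$ and $N\sum_{m>\mu}m2^{-m}\le\mu+2$. So the sum of the heights is $2N+H+O(\log^22N)$, which gives the length. On the stacks $1$, $3$ and $4$ the run replaces $\#$ by $\#$. On stack $2$ it replaces $H+1$ symbols by $H+1$ symbols.

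(ii) The left-hand side is $Nb\log\lambda+\sum_mN_m(x_mt+y_m\log2)$. Moreover $\sum_m|N_m-N2^{-m}|\le\mu+2$.

(iii) Some cycle has height $m$, and in it the verifier performed $m$ steps on $\xi$.
\end{proof}

\subsection{The entropy of the machine}
Let $p(z)=(1+z)^{40}(z+1+z^{-1})^b$. This polynomial does not depend on $K$, which is essential in Section 6.

\begin{thm}\label{realisation}
There is an integer $a_0$ with the following property. For every non-empty effectively closed $K\subseteq[0,1]^2$ there is a bounded complex $F_K$ of finite dimensional bimodules over a directed algebra, with cohomology in degrees at most $a_0$, such that
\[
h_t(F_K)=\log p(e^t)+f_K(t)\qquad\text{for all }t\in\mathbb R.
\]
\end{thm}
\begin{proof}
Let $F$ be the complex of the machine of $K$, and put $F_K=F^{10}$. By \eqref{power}, $F_K$ is a sum of complexes taken from a finite list that does not depend on $K$. This gives $a_0$. It remains to prove, for each fixed $t$, that
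\begin{equation}\label{goal}
h_t(F)=4\log(1+e^t)+\tfrac1{10}\bigl(b\log\lambda+f_K(t)\bigr).
\end{equation}

\emph{Lower bound.} Choose $\xi$ such that $v(\xi)$ is a point of $K$ at which $f_K(t)$ is attained. Start in phase (1), with $\#$ on top of the stacks $1$, $3$, $4$ and with the cells $(0,\xi_m)$ on stack $2$. The verifier never halts on $\xi$, so the machine performs cycles forever. The first $N$ cycles have heights at most $\log_2N+1$. By Lemma \ref{cycles} they form a run of length $10N+O(\log^2N)$ and excess $O(\log N)$, whose weight has logarithmic norm $N(b\log\lambda+f_K(t))+O(\log N)$. Proposition \ref{estimate} now shows that $F$ is not nilpotent and gives the inequality $\ge$ in \eqref{goal}.

\emph{Upper bound.} Fix $m$ and put $g=b\log\lambda+f_{K_m}(t)$. Since $f_{K_m}(t)\ge-|t|\ge-\log\lambda$, we have
\begin{equation}\label{penalty}
g\ge120\,r\log\lambda.
\end{equation}
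Let $\gamma$ be any run of length $n\geq 2$. The steps after its first tick, up to and including its last tick, form $N$ consecutive cycles, of greatest height $H$. If there are fewer than two ticks, put $N=H=0$. Let $n_0$ be the number of the remaining steps; at most one of them is a tick. By Lemma \ref{cycles} and the subadditivity of the excess,
\begin{align*}
n&=10N+n_0+4H+O(\log^2n),\\
s(\gamma)&\le12n_0+2H+8,\\
\log\nm{V_\gamma}&\le Ng+O(\log n).
\end{align*}
The last estimate follows from parts (ii) and (iii) of the lemma when $N\ge2^m$, and is trivial for the boundedly many smaller $N$. The constants may depend on $t$ and $m$, but not on $\gamma$. Therefore
\begin{align*}
\log\bigl(\nm{V_\gamma}\lambda^{r(s(\gamma)+1)}\bigr)
&\le\frac{ng}{10}-\frac{(n_0+4H)g}{10}+r(12n_0+2H)\log\lambda+O(\log^2n)\\
&\le\frac{ng}{10}+O(\log^2n),
\end{align*}
where the second inequality uses \eqref{penalty}. By Proposition \ref{estimate}, $h_t(F)\le4\log(1+e^t)+g/10$. Letting $m\to\infty$ and using \eqref{limit} completes the proof.
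\end{proof}

\section{Entropies and curvatures}

We deduce the theorems of the introduction from Theorem \ref{realisation}. Observe that if $u\in[0,1]$ is upper semicomputable, then $\{0\}\times[0,u]$ and $[0,u]\times\{0\}$ are effectively closed.

\subsection{Entropies and shifting numbers}

\begin{lem}\label{varieties}
The entropy function of a complex of bimodules $F$ over a directed algebra $\Sigma$ is also that of a Fourier--Mukai endofunctor of a smooth projective variety.
\end{lem}
\begin{proof}
A theorem of Orlov \cite[Theorem 5.8]{orlov} states that a proper dg category with a full exceptional collection is quasi-equivalent to the subcategory generated by an exceptional collection on a smooth projective variety $X$. This gives a fully faithful dg functor $\iota\colon\Db(\Sigma)\to\Db(X)$ with a left adjoint $\iota^*$. The dg functor $\widetilde F=\iota F\iota^*$ is of Fourier--Mukai type by \cite{toen}. If $G$ generates $\Db(X)$, then $\iota^*G$ generates $\Db(\Sigma)$, and
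\[
\mathsf{Hom}(G,\widetilde F^nG[i])\cong\mathsf{Hom}(\iota^*G,F^n\iota^*G[i])\qquad\text{for }n\ge1.
\]
The claim follows from \eqref{entropy}.
\end{proof}

\begin{cor}\label{numbers}
Theorem A holds.
\end{cor}
\begin{proof}
The settings (ii) and (iii) are special cases of (i), and the necessary conditions are Corollary \ref{necessary}. By Lemma \ref{varieties}, it is enough to realise the numbers over directed algebras.

The identity functor has entropy $0$. Let $h>0$ be upper semicomputable. Choose $N\geq 1$ with $Nh\ge\log p(1)$, and write
\[
Nh-\log p(1)=(j+u)\log2
\]
with an integer $j\ge0$ and $u\in[0,1)$. Then $u$ is upper semicomputable. For $K=\{0\}\times[0,u]$, the complex $F_K\otimes k^{2^j}$ has entropy $Nh$. By Lemma \ref{operations}, $h$ is an entropy too.

Let $\sigma$ be any upper semicomputable real number, and write $\sigma-\deg p=j+u$ with $j\in\mathbb Z$ and $u\in[0,1)$. For $K=[0,u]\times\{0\}$, the complex $F_K[j]$ has upper shifting number $\sigma$.
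\end{proof}

\subsection{Entropy functions}

\begin{cor}\label{functions}
Part \textnormal{(ii)} of Theorem B holds.
\end{cor}
\begin{proof}
Suppose that $|f(t)-\max(\alpha t,\beta t)|\le C$ for all $t$. A supporting line of the convex function $f$ then has slope in $[\alpha,\beta]$ and value at $0$ in $[-C,C]$. Choose an integer $N\ge1$ with $N\ge|\alpha|$, $N\ge|\beta|$ and $N\log2\ge C$. Let $K$ be the set of $(x,y)\in[0,1]^2$ such that
\[
(2x-1)Nt+(2y-1)N\log2\le f(t)\qquad\text{for all }t\in\mathbb Q.
\]
This set is effectively closed, because the rational pairs $(t,q)$ with $f(t)<q$ can be enumerated. Every supporting line of $f$ comes from a point of $K$. So $f(t)=2Nf_K(t)-Nt-N\log2$ for all real $t$. The complex $F_K^{2N}$ therefore has entropy function $f(t)+\log q(e^t)$, where $q(z)=(2z)^Np(z)^{2N}$.
\end{proof}

\begin{exmp}\label{corners}
Let $q_1,q_2,\dots$ be a computable enumeration of $\mathbb Q$. The function
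\[
f(t)=\sum_{j\ge1}2^{-j}\,\frac{|t-q_j|}{1+|q_j|}
\]
is admissible and has a corner at each rational number. By Corollary \ref{functions}, there is an entropy function with the same corners. The points $(e^t,e^{h_t(F)})$ then lie on no algebraic curve, even if $t$ is restricted to an arbitrarily small open interval.
\end{exmp}

\subsection{Curvatures}

\begin{cor}\label{curvatures}
Theorem C holds.
\end{cor}
\begin{proof}
If $\Lambda$ has finite global dimension, then $\curv\Lambda=0$. Otherwise $\beta_n\ge1$ for all $n$. The $m$-th syzygy of $\Lambda/J$ has length at most $d\beta_m$, where $d=\dim\Lambda$. Hence $\beta_{m+n}\le d\beta_m\beta_n$, and $\curv\Lambda=\inf_n(d\beta_n)^{1/n}\ge1$. The $\beta_n$ can be computed from the bar complex, so $\curv\Lambda$ is upper semicomputable.

Conversely, $k$ and $k[z]/(z^2)$ have curvatures $0$ and $1$. Let $\kappa>1$ be upper semicomputable. For an integer $a\ge\max(a_0,b)$, put
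\[
\chi(t)=\log p(e^t)+(a+2)t.
\]
This function is computable. It is strictly increasing, because $z^bp(z)$ is a polynomial with non-negative coefficients. Take $a$ so large that $\chi(-\log\kappa)\le0$, and write
\[
-\chi(-\log\kappa)=(j+u)\log2
\]
with an integer $j\ge0$ and $u\in[0,1)$. The left-hand side is a computable increasing function of $\kappa$, so $u$ is upper semicomputable.

Put $K=\{0\}\times[0,u]$ and $F=F_K\otimes k^{2^j}[a]$. The cohomology of $F$ lies in degrees at most $0$, and
\[
h_t(F)+2t=\chi(t)-\chi(-\log\kappa).
\]
This is negative for $e^t<1/\kappa$ and positive for $e^t>1/\kappa$. The cleft extension of Proposition \ref{tobimodule} therefore has curvature $\kappa$.
\end{proof}

\begin{rem}
The functors $F_K$ are not invertible, since $W$ has class zero in $K_0$ and this forces $F_K$ to act by zero on $K_0$. Corollary \ref{necessary} applies to autoequivalences, and in particular to Serre functors, but we do not determine which numbers these realise. We also do not know which admissible functions are entropy functions without the summand $\log q(e^t)$.
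\end{rem}

\end{document}
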